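# Homogeneous Stein manifolds and the uniformization of complex solvmanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Stein manifold homogeneous under a real Lie group is the product of a bounded homogeneous domain and a homogeneous space of a complex Lie group. We use this to determine exactly when the conclusion of Hasegawa's conjecture holds. A simply connected solvable Lie group with a left-invariant complex structure $J$ is Stein if and only if $\operatorname{tr}(J\circ\operatorname{ad}[x,Jx])\ge0$ for all $x$ in its Lie algebra. It is then the product of a bounded homogeneous domain and $\mathbb C^k$. Consequently, the universal cover of a compact complex solvmanifold is Stein if and only if the canonical bundle is nef, and it is $\mathbb C^n$ if and only if the first Bott–Chern class vanishes.

## 1. Introduction

A connected complex manifold is *homogeneous* if a connected real Lie group acts transitively on it by biholomorphisms. It is *complex-homogeneous* if a complex Lie group acts on it holomorphically and transitively. It is *pseudoconvex* if it has a continuous plurisubharmonic (psh) exhaustion function. Stein manifolds are pseudoconvex.

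### Previous results

Let $G$ be a simply connected solvable Lie group of dimension $2n$ with a left-invariant complex structure $J$. Snow [Sn] showed that $(G,J)$ is the universal cover of a domain in $\mathbb C^n$. Hasegawa [Ha] conjectured that $(G,J)\cong\mathbb C^n$ when $G$ is nilpotent, and that $(G,J)$ is Stein when $G$ is unimodular.

The first conjecture was proved by Hasegawa, Rollenske, Sillari, Tomassini and Wehler [HRSTW], after Kanda [K1] had treated nilpotent complex structures. Kanda [K2] disproved the second, using a complex structure on the Nakamura manifold. This leaves two questions: which $(G,J)$ are Stein, and which Stein manifolds arise?

Homogeneous manifolds are classified in complex dimensions two [OR] and three [W2]. In arbitrary dimension, the relevant structure theorems assume an invariant metric or a complex group:

- Kobayashi hyperbolic homogeneous manifolds are bounded homogeneous domains (Nakajima [Na]).
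- Homogeneous Kähler manifolds are described by the fundamental theorem of Dorfmeister and Nakajima [DN].
- Pseudoconvex complex-homogeneous manifolds have a Stein holomorphic reduction (Gilligan, Miebach and Oeljeklaus [GMO]; Gilligan [Gi2]).

For general real groups, Gilligan [Gi1] and Winkelmann [W1] studied the quotient by the Kobayashi pseudodistance. In [Gi1] this quotient is shown to be a bounded homogeneous domain under additional hypotheses, including compactness of the fibres.

### New results

**Theorem A.** *Every pseudoconvex homogeneous manifold $X$, and in particular every homogeneous Stein manifold, is biholomorphic to a product*
$$X\cong D\times F,$$
*where $D$ is a bounded homogeneous domain and $F$ is complex-homogeneous. If $X$ is contractible, then $F\cong\mathbb C^k$.*

Either factor may be a point. The projection to $D$ is canonical, because the vectors tangent to its fibres are exactly the vectors tangent to entire curves. No invariant metric is assumed, and the group is arbitrary.

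For a Lie algebra $\mathfrak g$ with an integrable complex structure $J$, put
$$\psi(x)=\tfrac12\operatorname{tr}(J\circ\operatorname{ad}x),\qquad \kappa(x,y)=\psi([x,y]).$$
Then $\kappa$ is a real $(1,1)$-form. For unimodular $\mathfrak g$ it is, up to normalization, Koszul's form [Ko], that is, minus the Chern–Ricci form. We write $\kappa\ge0$ if $\kappa(x,Jx)\ge0$ for all $x$.

**Theorem B.** *Let $G$ be a simply connected solvable Lie group, or more generally a contractible Lie group, of dimension $2n$. For a left-invariant complex structure $J$ on $G$, the following are equivalent.*

1. *$(G,J)$ is Stein.*
2. *$(G,J)$ is pseudoconvex.*
3. *$\kappa\ge0$.*
4. *$(G,J)\cong D\times\mathbb C^k$ for a bounded homogeneous domain $D$.*

*In this case $\dim_{\mathbb R}D=\operatorname{rank}\kappa$. In particular, $(G,J)\cong\mathbb C^n$ if and only if $\kappa=0$.*

A *complex solvmanifold* here means a compact quotient $M=(\Gamma\backslash G,J)$, with $G$ simply connected and solvable, $\Gamma$ a lattice and $J$ left-invariant.

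**Corollary C.** *Let $M$ be a complex solvmanifold of dimension $n$, with universal cover $\widetilde M$.*

1. *$\widetilde M$ is Stein $\iff$ $K_M$ is nef $\iff$ $K_M$ is pseudoeffective.*
2. *$\widetilde M\cong\mathbb C^n\iff c_1^{BC}(M)=0$. In particular, $\widetilde M\cong\mathbb C^n$ whenever $K_M$ is trivial or torsion.*

**Corollary D.** *Let $G$ be simply connected and solvable, and suppose all eigenvalues of all $\operatorname{ad}x$, $x\in\mathfrak g$, are purely imaginary. Then $(G,J)\cong\mathbb C^n$ for every left-invariant $J$.*

Corollary D contains Hasegawa's nilpotent conjecture. In Kanda's counterexample $\kappa$ is indefinite. In Section 7 we also show that every classical bounded symmetric domain occurs as the factor $D$ for some compact solvmanifold.

### Sources of the ideas

The proof of Theorem A starts from Forstnerič's observation [Fo] that the imaginary existence time of a complete holomorphic vector field on a Stein manifold is plurisuperharmonic. We combine it with the null foliation of the *bounded* psh functions, a variant of the foliation used in [GMO]. We also use a normalizer argument modelled on the Tits fibration, and Sibony's hyperbolicity criterion [Si]. In Theorem B, the sign of $\kappa$ comes from a finite-rank property in the spirit of Calabi's diastasis [Ca].

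## 2. Conventions and quoted results

Holomorphic vector fields are viewed as real vector fields with holomorphic flows, and multiplication by $i$ is $J$. *Complete* means complete in real time.

If $G$ acts on $X$ by biholomorphisms, put $\xi_X(x)=\frac{d}{dt}\big|_0\exp(t\xi)x$ for $\xi\in\mathfrak g$. Extend this to $\mathfrak g_{\mathbb C}$ by $(\xi+i\eta)_X=\xi_X+J\eta_X$. The *complex isotropy algebra* at $x$ is $\{\zeta\in\mathfrak g_{\mathbb C}:\zeta_X(x)=0\}$. For $X=(G,J)$ and $x=e$, it is $\mathfrak g^{0,1}=\{\xi+iJ\xi:\xi\in\mathfrak g\}$.

We use the following published theorems.

- **Palais [Pa].** A finite-dimensional Lie algebra of vector fields spanned by complete fields consists of complete fields. It integrates to an effective action of a connected Lie group. For a complex algebra of holomorphic fields, the group is complex and the action is holomorphic.
- **Grauert [Gr].** A holomorphic principal bundle with complex Lie structure group over a contractible Stein manifold is trivial.
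- **Nakajima [Na].** A Kobayashi hyperbolic homogeneous manifold is biholomorphic to a homogeneous Siegel domain, hence to a bounded homogeneous domain. Such domains are contractible and Stein.
- **Dorfmeister–Nakajima [DN].** A homogeneous Kähler manifold is a holomorphic fibre bundle over a bounded homogeneous domain. The fibre, with the induced metric, is the product of a flat and a compact simply connected homogeneous Kähler manifold. The latter is a flag manifold with an invariant metric [Bo].
- **Dorfmeister [Do].** If the holomorphic isometry group of a Kähler metric on a bounded homogeneous domain is transitive, then it contains a simply transitive split solvable subgroup.
- **Mostow [Mo].** Let $U\rtimes R$ be a complex linear algebraic group with $U$ unipotent and $R$ reductive, possibly disconnected. Every semisimple element is conjugate to an element of $R$.
- **[HO, p. 174].** The quotient of a simply connected solvable complex Lie group by a connected complex subgroup is biholomorphic to $\mathbb C^k$.

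We also use the root decomposition of normal $j$-algebras [PS], which is stated in Section 6.

## 3. Proof of Theorem A

### Three lemmas

Let $\theta$ be a complete holomorphic vector field on $X$. Let $a_\theta(x)\in(0,\infty]$ be the forward existence time of the integral curve of $J\theta$ starting at $x$. The fields $\theta$ and $J\theta$ commute. Hence the complex flow
$$\phi^\theta_t(x)=\exp(\operatorname{Re}t\cdot\theta)\exp(\operatorname{Im}t\cdot J\theta)\,x$$
is defined and holomorphic on the set $-a_{-\theta}(x)<\operatorname{Im}t<a_\theta(x)$.

The first lemma is due to Forstnerič [Fo] for Stein manifolds.

**Lemma 3.1.** *If $X$ is pseudoconvex, then $e^{-a_\theta}$ is a bounded psh function.*

*Proof.* Write $a=a_\theta$ and $\phi=\phi^\theta$. The function $a$ is lower semicontinuous. Let $f$ be a holomorphic map from a neighbourhood of the closed unit disc $\overline{\mathbb D}$ to $X$. Let $p$ be a polynomial with $0<\operatorname{Im}p<a\circ f$ on $\partial\mathbb D$.

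Call $s\in[0,1]$ *good* if $s\operatorname{Im}p<a\circ f$ on $\overline{\mathbb D}$. The good values form a relatively open interval containing $0$. Let $s_0$ be its supremum.

For good $s$, the map $f_s(z)=\phi_{sp(z)}(f(z))$ is a holomorphic disc. The boundaries of these discs lie in the compact set
$$\{\phi_{sp(z)}(f(z)):|z|=1,\ 0\le s\le1\}.$$
By the maximum principle for a psh exhaustion, the discs all lie in one compact set $K$. So for each $z\in\overline{\mathbb D}$, the curve $\phi_{it}(f(z))$, $0\le t<s_0\operatorname{Im}p(z)$, stays in the compact set $\bigcup_{-R\le r\le R}\phi_r(K)$, where $R=\max_{\overline{\mathbb D}}|p|$. This curve therefore extends beyond $t=s_0\operatorname{Im}p(z)$. Thus $s_0$ is good, and $s_0=1$.

In particular, $a(f(0))>\operatorname{Im}p(0)$, which is the mean of $\operatorname{Im}p$ on $\partial\mathbb D$. Taking the supremum over $p$ shows that $a(f(0))$ is at least the mean of $a\circ f$. Hence $-a$ is psh or identically $-\infty$. ∎

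**Lemma 3.2.** *Let $G$ be connected and let $\pi:X=G/H\to B=G/I$ be an equivariant holomorphic map of homogeneous manifolds, with $B$ contractible and Stein. Let $F$ be the fibre over $eI$, and let $\mathfrak p$ be the complex isotropy algebra at $eI$. Suppose $\zeta_X|_F$ is complete for every $\zeta\in\mathfrak p$. Then $F$ is complex-homogeneous and $X\cong B\times F$ over $B$.*

*Proof.* The group $I$ is connected because $B$ is simply connected. By Palais's theorem, the fields $\zeta_X|_F$, $\zeta\in\mathfrak p$, generate a complex Lie group $P$ acting effectively on $F$. The group $I$ acts on $F$ through a homomorphism $I\to P$, so $P$ is transitive.

Form the smooth principal $P$-bundle $\mathcal E=G\times_IP$ over $B$. We regard $\varepsilon=[g,p]$ as the map $g\circ p:F\to X$, which is a biholomorphism onto a fibre of $\pi$.

A tangent vector to $\mathcal E$ at $\varepsilon$ gives a vector field along the map $\varepsilon$. If this field is zero, the tangent vector is vertical, and then it is zero because $P$ acts effectively. Varying $g$ and $p$ shows that the fields obtained are exactly
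$$\zeta_X\circ\varepsilon,\qquad \zeta\in\mathfrak g+\operatorname{Ad}(g)\mathfrak p=\mathfrak g_{\mathbb C}.$$
They form a complex vector space. Hence $\mathcal E$ has a unique almost complex structure for which all evaluation maps $\varepsilon\mapsto\varepsilon(y)$, $y\in F$, are holomorphic. Locally, finitely many evaluations embed $\mathcal E$ in a power of $X$ with complex tangent spaces, so the structure is integrable.

The evaluation map $\mathcal E\times F\to X$ is smooth and separately holomorphic, hence holomorphic. It follows that the projection $\mathcal E\to B$ and the action $\mathcal E\times P\to\mathcal E$ are holomorphic. So $\mathcal E$ is a holomorphic principal bundle, and by Grauert's theorem it has a holomorphic section $\sigma$. The map $(b,y)\mapsto\sigma(b)(y)$ is a holomorphic bijection $B\times F\to X$. ∎

**Lemma 3.3.** *A contractible complex-homogeneous manifold $F$ is biholomorphic to $\mathbb C^k$.*

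*Proof.* Write $F=P/P_0$ with $P$ a simply connected complex group and $P_0$ connected. Choose maximal compact subgroups $K_0\subset K$ of $P_0\subset P$. The closed manifold $K/K_0$ is homotopy equivalent to $F$, so $K=K_0$.

The complex span of $\mathfrak k$ is a Levi subalgebra. Hence $P_0$ contains a Levi subgroup, and the radical of $P$ is transitive on $F$. Its isotropy group is connected, so [HO] applies. ∎

### The proof

Let $X=G/H$ be pseudoconvex, with $G$ connected and $x_0=eH$. For $\xi\in\mathfrak g$, write $a_\xi$ and $\phi^\xi$ for the objects attached to $\xi_X$.

**Step 1. The null foliation.** Let $\mathcal P$ be the set of bounded smooth psh functions on $X$, and put
$$\mathcal N_x=\bigcap_{u\in\mathcal P}\ker(i\partial\bar\partial u)_x\subset T_xX .$$
This distribution is $J$-invariant. It is $G$-invariant, hence a smooth subbundle. It is involutive because the forms $i\partial\bar\partial u$ are closed.

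If $u\in\mathcal P$, then $e^u\in\mathcal P$, and
$$i\partial\bar\partial e^u=e^u(i\partial\bar\partial u+i\partial u\wedge\bar\partial u).$$
Thus $du|_{\mathcal N}=0$, and $u$ is constant on the leaves of $\mathcal N$.

The same is true for every bounded psh function $u$. Indeed, let $\chi_\epsilon$ be standard mollifiers at $e\in G$. The functions $u_\epsilon(x)=\int_Gu(gx)\chi_\epsilon(g)\,dg$ belong to $\mathcal P$, smoothness following from transitivity. By upper semicontinuity and the submean inequality, every point is a Lebesgue point of $u$. Since $g\mapsto gx$ is a submersion, $u_\epsilon(x)\to u(x)$ for every $x$.

Lemma 3.1 now gives
$$a_\xi\text{ is constant on each leaf, for every }\xi\in\mathfrak g.\tag{3.1}$$

**Step 2. $\mathcal N$ consists of the vectors tangent to entire curves.** Bounded subharmonic functions on $\mathbb C$ are constant, so entire curves are tangent to $\mathcal N$.

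Conversely, write $v\in\mathcal N_x$ as $\xi_X(x)$ with $\xi\in\mathfrak g$. By invariance of $\mathcal N$, the curve $\exp(t\xi)x$ stays in the leaf through $x$. So $\exp(t\xi)$ preserves that leaf, and $\xi_X$ and $J\xi_X$ are everywhere tangent to it.

An integral curve of a field tangent to a leaf cannot leave the leaf, as one sees in a foliated chart. For small $t>0$, (3.1) therefore gives
$$a_\xi(x)=a_\xi(\phi^\xi_{it}(x))=a_\xi(x)-t.$$
Hence $a_\xi(x)=\infty$, and likewise $a_{-\xi}(x)=\infty$. So $t\mapsto\phi^\xi_t(x)$ is an entire curve tangent to $v$.

**Step 3. The foliation is holomorphic, and the fields tangent to a leaf are complete on it.** Let $\xi\in\mathfrak g$ and $t\in\mathbb C$. By (3.1), the domain of $\phi^\xi_t$ is a union of leaves. This map sends entire curves to entire curves, so by Step 2 it preserves $\mathcal N$ and sends leaves into leaves.

Choose a basis $\xi_1,\dots,\xi_m$ of $\mathfrak g$ and put
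$$\Phi_t=\phi^{\xi_1}_{t_1}\circ\dots\circ\phi^{\xi_m}_{t_m}.$$
Let $F$ be the leaf through $x_0$. Let $\Omega\subset\mathbb C^m$ be a polydisc about $0$ on which $\Phi_t(x_0)$ is defined. Then $\Phi$ is defined and holomorphic on all of $\Omega\times F$.

Near $0$, the map $t\mapsto\Phi_t(x_0)$ is a holomorphic submersion, and $\mathcal N_{\Phi_t(x_0)}=d\Phi_t(\mathcal N_{x_0})$. Thus $\mathcal N$ is a holomorphic subbundle.

The local flows of $\xi_X$ and $J\xi_X$ preserve $\mathcal N$. So every $\zeta_X$, $\zeta\in\mathfrak g_{\mathbb C}$, is an infinitesimal automorphism of the foliation. Such a field is tangent to a whole leaf as soon as it is tangent to it at one point. Hence
$$\mathfrak p:=\{\zeta\in\mathfrak g_{\mathbb C}:\zeta_X(x_0)\in\mathcal N_{x_0}\}=\{\zeta:\zeta_X\text{ is tangent to }F\}$$
is a complex subalgebra. By transitivity, $\mathfrak g+\mathfrak p=\mathfrak g_{\mathbb C}$.

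Fix $\zeta\in\mathfrak p$. In a complex Lie group with Lie algebra $\mathfrak g_{\mathbb C}$, write
$$\exp(s\zeta)=\exp(t_1(s)\xi_1)\cdots\exp(t_m(s)\xi_m),\qquad |s|<r,$$
with $t(s)\in\Omega$ holomorphic and $t(0)=0$. For each $y\in F$, the curve $s\mapsto\Phi_{t(s)}(y)$ is an integral curve of $\zeta_X$ near $s=0$, by Lie's theorem on local actions. By the identity theorem it is an integral curve on the whole disc $|s|<r$. Since $r$ does not depend on $y$,
$$\zeta_X|_F\text{ is complete for every }\zeta\in\mathfrak p.\tag{3.2}$$

**Step 4. The leaves are closed.** Let $I$ be the stabilizer of $F$ in $G$, and put $\mathfrak i=\mathfrak g\cap\mathfrak p$. The fields from $\mathfrak i$ span every tangent space of $F$. So $\exp\mathfrak i$ generates a subgroup of $I$ that is transitive on $F$.

Let $R=\{g\in G:\operatorname{Ad}(g)\mathfrak p=\mathfrak p\}$. This is a closed subgroup containing $I$, and hence $H$. Let $R^0$ be its identity component. The submanifold $Y=R^0x_0$ is the union of the leaves $gF$, $g\in R^0$.

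Since $\mathfrak g+\mathfrak p=\mathfrak g_{\mathbb C}$, the normalizer of $\mathfrak p$ in $\mathfrak g_{\mathbb C}$ is $\mathfrak r+\mathfrak p$. In particular, $\mathfrak r+\mathfrak p$ is a complex subalgebra.

The fields from $\mathfrak r$ are tangent to $Y$ and complete on it. So are the fields from $\mathfrak p$, by (3.2), because $\operatorname{Ad}(g)\mathfrak p=\mathfrak p$ for $g\in R^0$. By Palais's theorem, all fields from $\mathfrak r+\mathfrak p$ are complete on $Y$.

For $\xi\in\mathfrak r$, this applies to $i\xi$. Thus $t\mapsto\phi^\xi_t(x_0)$ is entire, and $\xi\in\mathfrak i$ by Step 2. Hence $\mathfrak r=\mathfrak i$ and $R^0\subset I\subset R$. So $I$ is closed.

**Step 5. The leaf space.** The fibres of $\pi:X\to B=G/I$ are the leaves of a holomorphic foliation. So $B$ is a homogeneous complex manifold with complex isotropy algebra $\mathfrak p$, and $\pi$ is a holomorphic submersion.

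The functions in $\mathcal P$ descend to $B$. By the definition of $\mathcal N$, some finite sum $u$ of them is strictly psh at $b_0=eI$.

We now follow Sibony [Si]. Take coordinates $z$ centred at $b_0$ and a cutoff function $\chi$ with small support, equal to $1$ near $b_0$. For large $C$, the function $w=\chi\log|z|^2+Cu$ is psh and bounded above on $B$. Let $f:\mathbb D\to B$ be holomorphic with $f(0)=b_0$. The maximum principle for $w(f(t))-\log|t|^2$ gives
$$\log|f'(0)|^2\le\sup w-Cu(b_0).$$
By homogeneity, the Kobayashi–Royden metric of $B$ is locally bounded below by a norm. So $B$ is hyperbolic [Ro], and by Nakajima's theorem it is a bounded homogeneous domain $D$.

By (3.2) and Lemma 3.2, $X\cong D\times F$ with $F$ complex-homogeneous. Lemma 3.3 gives the last assertion of Theorem A. ∎

## 4. A finite-rank potential for $\kappa$

In this section $G$ is any connected Lie group of dimension $2n$ with a left-invariant complex structure. Put $X=(G,J)$, $\mathfrak q=\mathfrak g^{0,1}$ and $\tau=\operatorname{tr}\circ\operatorname{ad}$. We extend $\tau$, $\psi$ and $\kappa$ complex-linearly, and we also regard $\kappa$ as a left-invariant form on $X$.

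Let $V=\Lambda^n\mathfrak g_{\mathbb C}$ with the adjoint action, and let $v_0$ span $\Lambda^n\mathfrak q$. The formula
$$v\wedge\bar w=h(v,w)\,v_0\wedge\bar v_0$$
defines a nondegenerate Hermitian form $h$ on $V$ with $h(v_0,v_0)=1$. For $g\in G$ we have $h(gv,gw)=\det\operatorname{Ad}(g)\,h(v,w)$. Hence
$$h(\zeta v,w)+h(v,\bar\zeta w)=\tau(\zeta)h(v,w),\qquad\zeta\in\mathfrak g_{\mathbb C}.\tag{4.1}$$

Put $\lambda(\zeta)=h(\zeta v_0,v_0)$. This is the trace of $\operatorname{ad}\zeta$ composed with the projection $\frac12(1+iJ)$ onto $\mathfrak q$. Thus
$$\lambda=\tfrac12\tau+i\psi,\qquad\lambda([\zeta,\zeta'])=i\kappa(\zeta,\zeta').\tag{4.2}$$
Since $\mathfrak q$ is a subalgebra, and by (4.1), we have for $W\in\mathfrak q$, $Z\in\bar{\mathfrak q}$ and $v\in V$
$$Wv_0=\lambda(W)v_0,\qquad h(Zv,v_0)=\lambda(Z)h(v,v_0).\tag{4.3}$$
In particular $\lambda|_{\mathfrak q}$ is a character. So $\kappa(\mathfrak q,\mathfrak q)=0$, and the real form $\kappa$ has type $(1,1)$.

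Define $\gamma:X\to\mathbb P(V)$ by $\gamma(g)=[gv_0]$. It is equivariant, and it is holomorphic because $\mathfrak q$ fixes $[v_0]$. Therefore it carries the local flow of each $\zeta_X$ to the linear flow $e^{t\zeta}$.

**Lemma 4.1.** *If $s$ is a local holomorphic lift of $\gamma$ to $V\setminus\{0\}$, then $h(s,s)>0$ and*
$$\kappa=-i\partial\bar\partial\log h(s,s).$$

*Proof.* Positivity follows from $\det\operatorname{Ad}(g)>0$. The right side is independent of the lift and is left-invariant. So it suffices to evaluate both sides on $(\xi,J\xi)$ at $e$.

Write $\xi=Z+\bar Z$ with $Z=\frac12(\xi-iJ\xi)\in\bar{\mathfrak q}$. Since $\bar Zv_0$ is a multiple of $v_0$,
$$\partial_t\partial_{\bar t}\big|_0\log h(e^{t\xi}v_0,e^{t\xi}v_0)=h(\xi v_0,\xi v_0)-|\lambda(\xi)|^2=h(Zv_0,Zv_0)-|\lambda(Z)|^2 .$$
By (4.1) and (4.3),
$$h(Zv_0,Zv_0)=\tau(\bar Z)\lambda(Z)-h(\bar ZZv_0,v_0)=\big(\tau(\bar Z)-\lambda(\bar Z)\big)\lambda(Z)+\lambda([Z,\bar Z]).$$
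Also $\tau(\bar Z)-\lambda(\bar Z)=\overline{\lambda(Z)}$. So the derivative equals
$$\lambda([Z,\bar Z])=-\tfrac12\kappa(\xi,J\xi).$$
The lemma follows because $i\,dt\wedge d\bar t$ takes the value $2$ on $(\partial_{\operatorname{Re}t},\partial_{\operatorname{Im}t})$. ∎

**Lemma 4.2.** *Let $\pi:X\to B$ be a surjective holomorphic submersion with $\kappa=\pi^*\kappa_B$. Let $f$ be a holomorphic map from a neighbourhood of $0\in\mathbb C$ to $B$ such that*
$$f^*\kappa_B=-i\partial\bar\partial\log\varphi(|z|^2),$$
*where $\varphi(r)=\sum\varphi_kr^k$ is real analytic near $0$ and $\varphi_0>0$. Then $\varphi$ is a polynomial.*

*Proof.* Lift $f$ locally to $X$. Lemma 4.1 gives a holomorphic $V$-valued map $s$ for which $\log h(s,s)-\log\varphi(|z|^2)$ is harmonic. After multiplying $s$ by a nowhere zero holomorphic function, we may assume $h(s,s)=\varphi(|z|^2)$.

Write $s=\sum s_kz^k$. Then $h(s_j,s_k)=\delta_{jk}\varphi_k$. The vectors $s_k$ with $\varphi_k\ne0$ are therefore linearly independent, and $V$ is finite-dimensional. ∎

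## 5. Semipositivity implies the product decomposition

**Lemma 5.1.** *Let $\mathfrak c\subset\mathfrak g_{\mathbb C}$ be a complex subalgebra with $\kappa|_{\mathfrak c}=0$. Suppose $\mathfrak c=\mathfrak c^+\oplus\mathfrak c^-$, where $\mathfrak c^+=\mathfrak c\cap\bar{\mathfrak q}$ and $\mathfrak c^-=\mathfrak c\cap\mathfrak q$. Let $C$ and $C^\pm$ be the corresponding simply connected groups.*

1. *Multiplication $C^+\times C^-\to C$ is biholomorphic.*
2. *Suppose also that $\mathfrak c=\mathfrak l_{\mathbb C}$ for a $J$-invariant subalgebra $\mathfrak l\subset\mathfrak g$, with simply connected group $\widetilde L$. Then the natural map $(\widetilde L,J)\to C/C^-\cong C^+$ is biholomorphic.*

*Proof.* The group $C$ acts on $\mathfrak g_{\mathbb C}$ and on $V$. By (4.2), $\lambda|_{\mathfrak c}$ integrates to a character $\chi:C\to\mathbb C^*$. By (4.3), the identity $h(cv_0,v_0)=\chi(c)$ holds for $c=\exp Z\exp W$ with $Z\in\mathfrak c^+$ and $W\in\mathfrak c^-$. By the identity theorem it holds on all of $C$. So $h(cv_0,v_0)$ never vanishes, which means that
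$$\operatorname{Ad}(c)\mathfrak q\cap\bar{\mathfrak q}=0\qquad\text{for all }c\in C.\tag{5.1}$$

By (5.1), every orbit of the action $(c^+,c^-)\cdot c=c^+c\,(c^-)^{-1}$ is open. The action is therefore transitive, with discrete stabilizers. Its orbit map at $e$ is a covering of the simply connected group $C$, hence bijective. This proves (1).

In case (2), the group $C$ has a complex conjugation, and (5.1) applied to $\bar c^{-1}c$ gives
$$\mathfrak l\cap\operatorname{Ad}(c)\mathfrak q\subset\operatorname{Ad}(c)\mathfrak q\cap\operatorname{Ad}(\bar c)\bar{\mathfrak q}=0.$$
The same covering argument shows that $\widetilde L\times C^-\to C$ is a diffeomorphism. The resulting equivariant diffeomorphism $\widetilde L\to C/C^-$ is holomorphic because $\mathfrak c^-=\mathfrak l^{0,1}$. ∎

**Proposition 5.2.** *Let $G$ be any simply connected Lie group, and suppose $\kappa\ge0$. Then $(G,J)\cong D\times L^+$, where $L^+$ is a simply connected complex Lie group and $D$ is a bounded homogeneous domain with $\dim_{\mathbb R}D=\operatorname{rank}\kappa$.*

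*Proof.* Let $L$ be the identity component of the coadjoint stabilizer of $\psi$. It is closed, it preserves $\kappa$, and its Lie algebra $\mathfrak l=\ker\kappa$ is $J$-invariant. By Lemma 5.1, $(\widetilde L,J)$ is biholomorphic to the simply connected complex group $L^+$ with Lie algebra $\mathfrak l^{1,0}$. In particular, bounded holomorphic functions on $\widetilde L$ are constant.

*The quotient $G/L$ is Kähler.* Put $\mathfrak p=\mathfrak q+\mathfrak l_{\mathbb C}$. On the symplectic space $(\mathfrak g/\mathfrak l,\kappa)$, the operator $J$ induces a positive compatible complex structure, whose $(0,1)$-space is $\mathfrak p/\mathfrak l_{\mathbb C}$. The $(0,1)$-spaces of all positive compatible complex structures form Siegel's space. This is a complex submanifold of a Grassmannian, biholomorphic to a bounded domain.

The map
$$l\mapsto\operatorname{Ad}(l)(\mathfrak p/\mathfrak l_{\mathbb C})$$
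sends $\widetilde L$ into Siegel's space. It is holomorphic because $[\mathfrak l^{0,1},\mathfrak p]\subset\mathfrak p$. Hence it is constant.

Thus $L$ normalizes $\mathfrak p$, and $\mathfrak p$ is a subalgebra. Since $\mathfrak p\cap\bar{\mathfrak p}=\mathfrak l_{\mathbb C}$ and $\mathfrak p+\bar{\mathfrak p}=\mathfrak g_{\mathbb C}$, it defines an invariant complex structure on $B=G/L$. The projection $X\to B$ is holomorphic, and $\kappa$ descends to an invariant Kähler form $\kappa_B$.

*The quotient is a bounded domain.* Apply the Dorfmeister–Nakajima theorem to $B$.

- A flat factor of positive dimension would contain a local curve on which $\kappa_B=i\partial\bar\partial|z|^2$. This is the case $\varphi(r)=e^{-r}$ of Lemma 4.2.
- A flag factor of positive dimension would contain a round $\mathbb P^1$, namely an orbit of a root subgroup $SU(2)$. This is the case $\varphi(r)=(1+r)^{-c}$ with $c>0$.

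Neither function is a polynomial. So both factors are points, and $B$ is a bounded homogeneous domain $D$. As $D$ is contractible, $L$ is simply connected.

*The fibration is trivial.* The algebra $\mathfrak p=\mathfrak l^{1,0}\oplus\mathfrak q$ satisfies the hypotheses of Lemma 5.1. Let $P$ and $Q$ be the simply connected groups of $\mathfrak p$ and $\mathfrak q$. The natural $L$-equivariant map $L\to P/Q$ is the composite of the biholomorphisms $L\cong L^+\cong P/Q$ given by that lemma. So $P$ acts holomorphically on the fibre $L$, extending left translations.

The field induced by $\zeta\in\mathfrak p$ through this action is $\zeta_X|_L$. Indeed, the two fields agree at $e$ for $\zeta\in\mathfrak l$ and for $\zeta\in\mathfrak q$, and $\mathfrak p=\mathfrak l+\mathfrak q$. By $L$-equivariance they agree everywhere. So all $\zeta_X|_L$ are complete, and Lemma 3.2 gives $X\cong D\times L\cong D\times L^+$. ∎

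If $G$ is contractible, then so is $L^+$, and $L^+\cong\mathbb C^k$ by Lemma 3.3. This proves (3)⇒(4) in Theorem B. It also proves the rank formula, since the dimension of $D$ is determined by the entire curves of $X$. The implications (4)⇒(1)⇒(2) are clear.

## 6. Pseudoconvexity implies semipositivity

It remains to prove (2)⇒(3). Let $G$ be contractible and let $X=(G,J)$ be pseudoconvex. Section 3 gives a holomorphic fibration $\pi:X\to D=G/I$ with contractible fibre $F=I$. By (3.2), the fields from $\mathfrak i_{\mathbb C}\subset\mathfrak p$ are complete on $F$.

The group $I$ is solvable. This is clear if $G$ is solvable. In general, $I$ acts freely on $F$, so it injects into the complex Lie group $P$ from the proof of Lemma 3.2. A Levi subgroup of $I$ therefore has finite centre. If it were nontrivial, it would contain a circle. But a contractible Lie group has no nontrivial compact subgroup.

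**Step 1. $\kappa(\mathfrak i,\mathfrak i)=0$.** Let $U\subset GL(V)$ be the connected group generated by $[\mathfrak i,\mathfrak i]_{\mathbb C}$. By Lie's theorem it is unipotent, hence algebraic. It is normalized by $I$. Completeness of the fields from $\mathfrak i_{\mathbb C}$ gives
$$U[v_0]\subset\gamma(F)=I[v_0].$$
In particular, $h(w,w)>0$ for all $w\in Uv_0$.

Fix $u\in U$ and put $\mu=h(uv_0,uv_0)$. We claim that $\mu=1$. Write $uv_0=Tv_0$, where $T\in GL(V)$ is a scalar multiple of the action of an element of $I$. Then $T$ normalizes $U$, and $\mu^{-1/2}T$ is $h$-unitary. The semisimple part $\mu^{-1/2}T_s$ is then also $h$-unitary.

Let $\Sigma$ be the Zariski closure of the group generated by $u^{-1}T$. It is abelian, fixes $v_0$ and normalizes $U$. Write $\Sigma=\Sigma_s\times\Sigma_{\mathrm{un}}$ for its decomposition into semisimple and unipotent parts. The algebraic group
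$$U\Sigma=(U\Sigma_{\mathrm{un}})\rtimes\Sigma_s$$
contains $T$, and hence $T_s$. By Mostow's theorem, $T_s$ is conjugate in this group to an element of $\Sigma_s$. So $T_s$ fixes a point $w\in U\Sigma v_0=Uv_0$. Then
$$0<h(w,w)=h(T_sw,T_sw)=\mu\,h(w,w),$$
which proves the claim.

Differentiating $h(uv_0,uv_0)=1$ shows that $\operatorname{Re}\lambda=0$ on the complex space $[\mathfrak i,\mathfrak i]_{\mathbb C}$. So $\lambda$ vanishes there, and $\kappa(\mathfrak i,\mathfrak i)=0$ by (4.2). By left-invariance, $\kappa$ restricts to zero on every fibre of $\pi$.

**Step 2. $\kappa(\mathfrak i,\mathfrak g)=0$.** Let $\xi\in\mathfrak i$ and $\eta\in\mathfrak g$. By Steps 2 and 3 of Section 3, for some $\epsilon>0$ the holomorphic map
$$f(z,t)=\phi^\eta_z\phi^\xi_t(e)$$
is defined for $|z|<\epsilon$ and all $t\in\mathbb C$. Each curve $f(z,\cdot)$ lies in a fibre of $\pi$. The map $s(z,t)=e^{z\eta}e^{t\xi}v_0$ lifts $\gamma\circ f$.

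By Step 1 and Lemma 4.1, $\log h(s,s)$ is harmonic in $t$. So it equals $2\operatorname{Re}g_z(t)$ for an entire function $g_z$. Polarization gives
$$h\big(s(z,t),s(z,0)\big)=\exp\big(g_z(t)+\overline{g_z(0)}\big).$$
The left side is an exponential polynomial in $t$ whose exponents are eigenvalues of $\xi$ on $V$. It has exponential type and no zeros. Hence $g_z$ is affine, and its slope is one of these eigenvalues.

The slope equals $\partial_t\log h(s,s)$, so it is continuous in $z$. Since it takes values in a finite set, it is constant. Thus $\partial_{\bar z}\partial_t\log h(s,s)=0$, and Lemma 4.1 gives $\kappa(\xi,\eta)=0$.

The form $\kappa$ is closed and the fibres of $\pi$ are connected. Therefore $\kappa=\pi^*\kappa_D$ for a closed $G$-invariant real $(1,1)$-form $\kappa_D$ on $D$.

**Step 3. $\kappa_D\ge0$.** Let $\beta$ be the Bergman form of $D$. For small $\epsilon>0$, the form $\beta+\epsilon\kappa_D$ is a $G$-invariant Kähler form. By Dorfmeister's theorem, it is preserved by a simply transitive split solvable group $S$ of automorphisms of $D$. This group preserves $\beta$, hence also $\kappa_D$.

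Identify $D$ with $S$, and let $j$ be the induced complex structure on $\mathfrak s$. Then $(\mathfrak s,j)$ is a normal $j$-algebra, and it has the following structure [PS, Chapter 2].

There is an abelian subalgebra $\mathfrak a$ with basis $A_1,\dots,A_r$ and dual basis $\alpha_1,\dots,\alpha_r$. Its root spaces give a decomposition $\mathfrak s=\mathfrak s(0)\oplus\mathfrak s(\frac12)\oplus\mathfrak s(1)$, where
$$\mathfrak s(0)=\mathfrak a\oplus\bigoplus_{k<l}\mathfrak s_{(\alpha_l-\alpha_k)/2},\qquad
\mathfrak s(\tfrac12)=\bigoplus_k\mathfrak s_{\alpha_k/2},\qquad
\mathfrak s(1)=\bigoplus_k\mathbb RE_k\oplus\bigoplus_{k<l}\mathfrak s_{(\alpha_l+\alpha_k)/2}.$$
Here $\mathbb RE_k=\mathfrak s_{\alpha_k}$, and
$$jE_k=A_k,\qquad j\mathfrak s_{(\alpha_l-\alpha_k)/2}=\mathfrak s_{(\alpha_l+\alpha_k)/2},\qquad j\mathfrak s_{\alpha_k/2}=\mathfrak s_{\alpha_k/2}.$$

*Claim. Let $\sigma$ be a closed $j$-invariant real $2$-form on $\mathfrak s$. If $c_k:=\sigma(E_k,jE_k)\ge0$ for all $k$, then $\sigma\ge0$.*

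To prove the claim, let $A=\sum A_k$. Then $\operatorname{ad}A$ acts on $\mathfrak s(\nu)$ as multiplication by $\nu$. Put $\ell=\sigma(A,\cdot)$. For $x\in\mathfrak s(\mu)$ and $y\in\mathfrak s(\nu)$, closedness gives
$$(\mu+\nu)\,\sigma(x,y)=\ell([x,y]).$$
So $\sigma(x,y)=0$ if $\mu+\nu>1$. Since $j\mathfrak s(\nu)=\mathfrak s(1-\nu)$, the same holds if $\mu+\nu<1$. Consequently $\ell$ vanishes on $\mathfrak s(0)+\mathfrak s(\frac12)$, and $\sigma(x,y)=\ell([x,y])$ for all $x,y$.

For $y\in\mathfrak s_{(\alpha_l+\alpha_k)/2}$ with $k<l$, we have
$$\tfrac12\ell(y)=\sigma(A_l,y)=-\sigma(E_l,jy)=-\ell([E_l,jy])=0,$$
because $(3\alpha_l-\alpha_k)/2$ is not a root. Also $\ell(E_k)=-c_k$. Writing $E_k^*$ for the coefficient of $E_k$ in the root decomposition, we obtain
$$\sigma=\sum_kc_k\sigma_k,\qquad\sigma_k(x,y)=-E_k^*([x,y]).$$

Now $\mathfrak s$ is the direct sum of the $j$-invariant spaces
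$$\mathfrak s^k=\mathbb RA_k\oplus\mathbb RE_k\oplus\mathfrak s_{\alpha_k/2}\oplus\bigoplus_{m<k}\big(\mathfrak s_{(\alpha_k-\alpha_m)/2}\oplus\mathfrak s_{(\alpha_k+\alpha_m)/2}\big).$$
The list of roots shows that $\sigma_k(x,y)$ depends only on the $\mathfrak s^k$-components of $x$ and $y$.

The same expansion applies to the Bergman form, giving $\beta=\sum b_k\sigma_k$ with all $b_k>0$. Restricting $\beta$ to $\mathfrak s^k$ shows that $\sigma_k(x,jx)\ge0$. This proves the claim.

Finally take $\sigma=\kappa_D$. The subgroup with Lie algebra $\mathbb RA_k+\mathbb RE_k$ is a holomorphic curve in $D$. It is equivariantly biholomorphic to the upper half-plane with its affine group. On this curve, $\kappa_D$ is a constant multiple of the Poincaré form. In a disc coordinate it equals
$$-2c_k\,i\partial\bar\partial\log(1-|z|^2).$$
By Lemma 4.2, $(1-r)^{2c_k}$ is a polynomial in $r$. So $c_k\ge0$ for every $k$, and the claim gives $\kappa_D\ge0$. This completes the proof of Theorem B. ∎

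## 7. Applications and examples

**Proof of Corollary C.** The group $G$ is unimodular because it has a lattice. The kernel of the evaluation map $X\times\mathfrak g_{\mathbb C}\to TX$ has fibre $\operatorname{Ad}(g)\mathfrak q$ at $g$. Taking determinants gives an equivariant isomorphism $K_X\cong\gamma^*\mathcal O(-1)$.

Thus $h$ defines an invariant metric on $K_X$, whose curvature is $\kappa$ by Lemma 4.1. So $\kappa/2\pi$ represents $c_1^{BC}(K_M)$. If $\kappa\ge0$, then $K_M$ is nef and pseudoeffective. If $\kappa=0$, then $c_1^{BC}(M)=0$.

For the converses we use the standard averaging argument; compare [AT] for the case where $K_M$ is torsion. For $x\in\mathfrak g$ there is an invariant semipositive $(n-1,n-1)$-form $\Omega_x$ with
$$\kappa\wedge\Omega_x=\kappa(x,Jx)\,\mathrm{vol}.$$
The form $\partial\bar\partial\Omega_x$ is invariant, exact and of top degree on $M$, so it is zero. Hence $\int_M\kappa\wedge\Omega_x$ can be computed from any form or current in the Bott–Chern class of $\kappa$.

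This integral is therefore nonnegative if $K_M$ is nef or pseudoeffective, and zero if $c_1^{BC}(M)=0$. So $\kappa\ge0$ in the first two cases and $\kappa=0$ in the last. Theorem B completes the proof. ∎

**Proof of Corollary D.** Here $\tau=0$, so $\lambda=i\psi$. Let $x\in[\mathfrak g,\mathfrak g]$ and put $W=x+iJx\in\mathfrak q$. By Lie's theorem, $\operatorname{ad}W$ has the same eigenvalues as $i\operatorname{ad}(Jx)$, and these are real. Hence
$$\operatorname{tr}(\operatorname{ad}W|_{\mathfrak q})=\lambda(W)=i\psi(x)-\psi(Jx)$$
is real. So $\psi(x)=0$. Thus $\kappa=0$, and Theorem B applies. ∎

**Kanda's example.** In the notation of [K2], $\mathfrak q$ has the basis $W_1=T_1+X_1$, $W_2=T_2$, $W_3=Y_2$. The nonzero brackets are $[T_k,X_k]=X_k$ and $[T_k,Y_k]=-Y_k$, and conjugation exchanges the indices $1$ and $2$ of $T,X,Y$. Thus
$$[W_1,\overline W_1]=[W_2,\overline W_2]=0,\qquad\lambda([W_1,\overline W_2])=-\lambda(X_1)=1.$$
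So $\kappa$ is indefinite, and Theorem B recovers the failure of the Stein property.

**Domains that occur for compact solvmanifolds.** For Inoue surfaces and Oeljeklaus–Toma manifolds, $D$ is a polydisc. The following variant of Inoue's construction gives many other domains. Related constructions over number fields appear in [MO].

**Proposition 7.1.** *Let $D$ be a bounded homogeneous domain with normal $j$-algebra $\mathfrak s=\mathfrak a\oplus\mathfrak n$, where $\mathfrak n$ is the sum of the root spaces. Suppose $\mathfrak n$ has a basis of root vectors $e_1,\dots,e_d$ with rational structure constants. Then $D\times\mathbb C^d$ is the universal cover of a complex solvmanifold.*

The hypothesis holds for all classical bounded symmetric domains, as their matrix realizations show.

*Proof.* Let $\varepsilon>1$ be the real root of $t^3-t-1$ and let $\varepsilon'$ be a non-real root. Choose $c\in\mathbb C$ with $e^{c\log\varepsilon}=\varepsilon'$. Let $N$ and $N_{\mathbb C}$ be the simply connected groups of $\mathfrak n$ and $\mathfrak n_{\mathbb C}$. Let $A\in\mathfrak a$ act on $N$ by $e^{\operatorname{ad}A}$ and on $N_{\mathbb C}$ by $e^{c\operatorname{ad}A}$. The solvable group
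$$G=(N\times N_{\mathbb C})\rtimes\mathfrak a=N_{\mathbb C}\rtimes S$$
acts simply transitively by biholomorphisms on $D\times N_{\mathbb C}\cong D\times\mathbb C^d$, through $(m,s)(z,m')=(sz,\,m\cdot s(m'))$. This defines a left-invariant complex structure on $G$.

Embed $\Lambda=\bigoplus_i\mathbb Z[\varepsilon]e_i$ in $\mathfrak n\oplus\mathfrak n_{\mathbb C}$ using $\varepsilon\mapsto(\varepsilon,\varepsilon')$. It is a full lattice in a rational form of this real Lie algebra. By Malcev's theorem [Ra, Chapter II], $\exp\Lambda$ generates a lattice $\Gamma_0\subset N\times N_{\mathbb C}$.

Every root takes values in $\frac12\mathbb Z$ on $A_k$. So $2(\log\varepsilon)A_k$ acts on each summand of $\Lambda$ by an integer power of the unit $\varepsilon$, and therefore normalizes $\Gamma_0$. Hence $\Gamma_0\rtimes\bigoplus_k2(\log\varepsilon)\mathbb ZA_k$ is a lattice in $G$. ∎

**The hypotheses are needed.** Theorem A fails without pseudoconvexity. Kanda's example is contractible and not Stein, so by Lemma 3.3 it is not a product $D\times F$ of the stated kind.

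The implication (1)⇒(3) of Theorem B fails for general simply connected groups. Let $SL_2(\mathbb C)=SU(2)\,AN$ be the Iwasawa decomposition. The group $SU(2)\times AN$ acts simply transitively on the Stein manifold $SL_2(\mathbb C)$ by $(k,b)x=kxb^{-1}$. Here Lemma 4.1 gives
$$\kappa=-2i\partial\bar\partial\log\big(|x_{11}|^2+|x_{21}|^2\big),$$
which is not semipositive.
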